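\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\WR}{\mathcal{WR}}
\newcommand{\LL}{\mathrm L}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\ca}{\curvearrowright}
\newcommand{\bt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

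\begin{document}

\title{Embeddings into von Neumann algebras of wreath-like products with arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a wreath-like product of an arbitrary nontrivial countable group $C$ and a nonamenable subgroup of a hyperbolic group, acting on a set $I$ with amenable stabilizers. We consider a class of ICC property (T) groups $G$ which contains all those with a nontrivial amenable normal subgroup. We prove that every embedding of $\LL(G)$ into an amplification of $\LL(H)$ is the direct sum of an embedding coming from group homomorphisms and one which intertwines into $\LL(C^{(I)})$. Both algebras may be twisted by arbitrary $2$-cocycles. As an application, every such $H$ which is ICC and has property (T) is W$^*$-superrigid, also with respect to twists and finite index bimodules.
\end{abstract}

\section{Introduction}

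Wreath-like products were introduced by Chifan, Ioana, Osin and Sun in \cite{CIOS1}. Given groups $C$, $D$ and an action $D\ca I$, one writes $H\in\WR(C,D\ca I)$ if there is an exact sequence
$$1\longrightarrow C^{(I)}=\bigoplus_{i\in I}C_i\longrightarrow H\stackrel{\chi}{\longrightarrow}D\longrightarrow 1$$
with $C_i\cong C$ and $hC_ih^{-1}=C_{\chi(h)i}$ for all $h\in H$, $i\in I$. The group $C$ is the \emph{base}. For the translation action of $D$ on itself the notation is shortened to $\WR(C,D)$. The sequence need not split, and this leaves room for property (T). All groups and index sets in this paper are countable, apart from groups of unitaries.

Let $\mathcal C_1$ be the class of those $H$ for which $C$ is nontrivial abelian, $D$ is a nontrivial ICC subgroup of a hyperbolic group, and the stabilizers of $D\ca I$ are amenable. Let $\mathcal C_0\subset\mathcal C_1$ be the subclass in which the nontrivial elements of $D$ have virtually cyclic centralizers. The property (T) groups in $\mathcal C_1$ are W$^*$-superrigid \cite{CIOS1}. The main theorem of \cite{CIOS3} describes the embeddings $\LL(G)\to\LL(H)^t$ when $H\in\mathcal C_0$ and $G$ is an ICC property (T) group with an abelian normal subgroup $A$ such that $\LL(A)$ is a Cartan subalgebra of $\LL(G)$. All of them come from group homomorphisms and finite dimensional representations. The proof goes through orbit equivalence and needs Cartan subalgebras on both sides.

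Several related results are known. Isomorphisms between the factors of two property (T) wreath-like products with abelian or ICC bases are described in \cite[Theorem 2.9]{CIOS2}, and Jones index sets for abelian bases are studied in \cite{CL25}. Both papers allow certain relatively hyperbolic groups $D$, which we do not treat. Superrigidity of twisted factors is proved in \cite[Theorem F]{CFOT25} and, for products, in \cite[Corollary 8.9]{Tw26}, when the base is abelian and the cocycle is trivial on $C^{(I)}$. For amenable bases, Chifan and Yang \cite{CY26} proved that $H$ is bi-exact.

In this paper we prove embedding rigidity with no assumption on the base, on centralizers in $D$, or on the cocycles. We also remove the Cartan condition on $G$.

\begin{defn}\label{class}
Let $\mathcal C_*$ be the class of groups $H\in\WR(C,D\ca I)$ such that
\begin{enumerate}
\item[(a)] $C$ is nontrivial and $I$ is nonempty;
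\item[(b)] $D$ is nonamenable, weakly amenable and bi-exact;
\item[(c)] the stabilizers of $D\ca I$ are amenable.
\end{enumerate}
We say that a group $G$ satisfies $(\ast)$ if it has an infinite normal subgroup $A$ such that every finitely generated subgroup of $A$ is amenable or has infinite centralizer in $G$.
\end{defn}

Subgroups of hyperbolic groups are weakly amenable and bi-exact \cite{Oz08,Oz04}, so $\mathcal C_1\subset\mathcal C_*$. Condition $(\ast)$ holds for every group with an infinite amenable normal subgroup. It also holds for every wreath-like product with nontrivial base and infinite index set.

For a $2$-cocycle $\nu\in Z^2(H,\mathbb T)$, we write $\LL_\nu(H)^t$ for a corner $p\mathbb M_m(\LL_\nu(H))p$ with $(\Tr\otimes\tau)(p)=t$. An \emph{embedding} is a unital $*$-homomorphism $\theta\colon\LL_\mu(G)\to\LL_\nu(H)^t$. If $(u_g)$ and $(v_h)$ are the canonical unitaries, then $\xi\mapsto\theta(u_g)\xi v_h^*$ is a projective representation of $G\times H$ on $p(\mathbb C^m\otimes\ell^2H)$. We call $\theta$ \emph{standard} if this space is an orthogonal sum of finite dimensional subspaces which are permuted by $G\times H$. The same definition applies to bimodules.

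A standard embedding is a direct sum of embeddings given by three pieces of data: a finite subgroup $F<H$, an injective homomorphism from a finite index subgroup of $G$ to $\mathrm N_H(F)/F$, and a finite dimensional projective representation (Theorem \ref{explicit}). When the groups $F$ and the cocycles are trivial, this is the notion used in \cite{PV21,CIOS3}.

\begin{thm}\label{main}
Let $G$ be an ICC property (T) group satisfying $(\ast)$, and let $H\in\WR(C,D\ca I)$ belong to $\mathcal C_*$. Let $\mu\in Z^2(G,\mathbb T)$, $\nu\in Z^2(H,\mathbb T)$, and let $\theta\colon\LL_\mu(G)\to\LL_\nu(H)^t$ be an embedding.

Then there is a projection $z\in\theta(\LL_\mu(G))'\cap\LL_\nu(H)^t$ such that $\theta(\cdot)(1-z)$ is standard and $\theta(\LL_\mu(G))z\prec^{\rm s}\LL_\nu(C^{(I)})$. If $C$ is amenable, or more generally has the Haagerup property, then $z=0$.
\end{thm}

Here $\prec^{\rm s}$ is Popa's strong intertwining relation. The summand $z$ cannot be avoided for general $C$, since any embedding into $\LL(C)$ is also an embedding into $\LL(H)$. The following special case already contains \cite[Theorem 1.3]{CIOS3}.

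\begin{cor}\label{torsionfree}
Let $G$ and $H$ be as in Theorem \ref{main}. Assume that $\LL(G)$ embeds into no amplification of $\LL(C^{(I)})$, which is the case if $C$ is amenable. Assume also that $H$ is torsion-free, or that the nontrivial finite order elements of $D$ have amenable centralizers.

If $p\in\LL(H)$ is a nonzero projection and $\theta\colon\LL(G)\to p\LL(H)p$ is an embedding, then $p=1$ and $\theta(u_g)=\rho(g)uv_{\delta(g)}u^*$ for a character $\rho$, an injective homomorphism $\delta\colon G\to H$ and a unitary $u\in\LL(H)$. Moreover, $\LL(G)$ embeds into some $\LL(H)^t$ if and only if a finite index subgroup of $G$ embeds into $H$, and every such $t$ is an integer.
\end{cor}

\begin{rem}
Without an assumption on torsion, the conclusion $p=1$ fails already for $H\in\mathcal C_1$ (Example \ref{finiteF}). Thus the finite groups $F$ are needed.

Condition $(\ast)$ is close to necessary for $G$ to embed into $H$. Suppose that $G<H$ has property (T), that $\chi(G)$ is infinite and that $A=G\cap C^{(I)}$ is nontrivial. Then $G$ has infinite orbits on $I$, so any element of $A$ has a $G$-conjugate supported outside a given finite set. Hence $A$ satisfies the condition in $(\ast)$. The property (T) subgroups of $H$ that we miss therefore embed into $D$ or virtually into $C^{(I)}$. We do not know whether $(\ast)$ can be dropped. For $H=C\wr D$ this would include a description of all embeddings of property (T) group factors into $\LL(D)$.
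\end{rem}

We prove Theorem \ref{main} in a form which allows direct products of groups in $\mathcal C_*$ (Theorem \ref{rigembed}). Applied to a comultiplication, it gives the following. A bimodule is called \emph{bifinite} if it is finitely generated on both sides.

\begin{thm}\label{super}
Let $H\in\mathcal C_*$ be an ICC group with property (T), let $\Lambda$ be any countable group, and let $\nu\in Z^2(H,\mathbb T)$, $\mu\in Z^2(\Lambda,\mathbb T)$. Then every bifinite $\LL_\nu(H)$-$\LL_\mu(\Lambda)$-bimodule is standard.

If $\Lambda$ is ICC and $\theta\colon\LL_\nu(H)\to\LL_\mu(\Lambda)^t$ is an isomorphism, then $t=1$ and $\theta(u_g)=\rho(g)uv_{\delta(g)}u^*$ for an isomorphism $\delta\colon H\to\Lambda$, a map $\rho\colon H\to\mathbb T$ and a unitary $u$. In particular, $H$ is W$^*$-superrigid.
\end{thm}

\begin{ex}\label{exist}
By \cite[Theorem 2.7]{CIOS2}, for every nontrivial finitely generated group $C$ there is a property (T) group $H\in\WR(C,D)$ with $D$ non-elementary hyperbolic. Such a group is ICC and belongs to $\mathcal C_*$. Consequently, every countable group is a subgroup of a property (T) group which satisfies the conclusion of Theorem \ref{super}.
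\end{ex}

Property (T) alone does not imply W$^*$-superrigidity, by counterexamples of OpenAI and Zhou (see \cite{Zh26}). Superrigidity for arbitrary cocycles and bifinite bimodules was first proved by Donvil and Vaes \cite{DV24}, for certain left-right wreath products. The preprint \cite{OAI26} treats property (T) lattices over local fields of characteristic zero.

The proof of Theorem \ref{main} has three steps. First, the dichotomy of Popa and Vaes \cite{PV12} and a relative solidity lemma produce an invariant abelian subalgebra of the basic construction for $\LL(C^{(I)})\subset\LL(H)$. This step follows the opening of the proof in \cite{CIOS3}, and the abelian algebra takes over the role of the Cartan subalgebra. Second, we find a discrete invariant partition inside this algebra. Here we use a Markov operator supplied by property (T), where \cite{CIOS3} uses orbit equivalence rigidity in the style of \cite{Po04}. Third, we refine the partition into finite dimensional pieces by a rigidity theorem for modules of finite dimension over $\LL(C^{(I)})$ (Theorem \ref{modules}). The last two steps use a deformation by random subsets of $I$, a variant of the tensor length deformation of \cite{Io06}. Colouring $I$ at random takes the place of the iteration in Popa's malleability argument \cite{Po03}.

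\section{Two constructions with wreath-like products}

A group $D$ is \emph{bi-exact} if it is exact and there is a map $\eta\colon D\to\Prob(D)$ with
\begin{equation}\label{biexact}
\lim_{x\to\infty}\|\eta(bxb')-b\eta(x)\|_1=0\quad\text{for all } b,b'\in D.
\end{equation}
Exactness means that there are finitely supported maps $D\ni d\mapsto f^l_d\in\ell^\infty(D)_+$, $l\in\mathbb N$, with
\begin{equation}\label{exact}
\sum_df^l_d=1\quad\text{and}\quad\lim_{l\to\infty}\Big\|\sum_d|s\cdot f^l_d-f^l_{sd}|\Big\|_\infty=0\quad\text{for all }s\in D.
\end{equation}
See \cite[Chapters 5 and 15]{BO08}.

The next lemma is the weight construction of Chifan and Yang \cite{CY26}, which extends \cite[Section 15.3]{BO08}. We give the argument because we need it for nonamenable bases.

\begin{lem}\label{weights}
Let $H\in\WR(C,D\ca I)$ with $I\neq\emptyset$, and put $N=C^{(I)}$. There is a map $\zeta\colon H\to\Prob(I)$ such that, for all $a,h\in H$, we have $\|\zeta(ash)-h^{-1}\zeta(s)\|_1\to0$ as $s\to\infty$ inside any coset of $N$.
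\end{lem}

\begin{proof}
The group $N\rtimes H$ acts on $N$ by $(b,h)c=bhch^{-1}$. It acts on $X=\bigsqcup_iC_i$ by $(b,h)x=b_{hi}hxh^{-1}$ for $x\in C_i$. Enumerate $N\rtimes H$. Exhaust $X$ by finite sets $X_1\subset X_2\subset\cdots$ such that $\gamma^{\pm1}X_l\subset X_{l+1}$ for the first $l$ group elements $\gamma$. The function $w(x)=\min\{l\mid x\in X_l\}$ is proper, and $w\circ\gamma-w$ is bounded for each $\gamma$.

Put $Z(c)=\sum_{i\in\supp c}w(c_i)\delta_i$. For fixed $\gamma=(b,h)$ we have
$$\|Z(\gamma c)-hZ(c)\|_1=O(1+|\supp c|).$$
Indeed, if exactly one of $c_i$ and $(\gamma c)_{hi}$ is trivial, then $hi\in\supp b$ and the other one is determined by $\gamma$ and $i$. Since $w$ is proper, $(1+|\supp c|)/\|Z(c)\|_1\to0$ as $c\to\infty$. So $\zeta_0=Z/\|Z\|_1$, defined arbitrarily at $1$, satisfies $\|\zeta_0(bhch^{-1})-h\zeta_0(c)\|_1\to0$.

Choose a transversal $T$ for $H/N$ and set $\zeta(tc)=\zeta_0(c)$ for $t\in T$, $c\in N$. If $ath=t'b$ with $t'\in T$ and $b\in N$, then $atch=t'bh^{-1}ch$. The assertion follows.
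\end{proof}

The second construction shows that the centralizer condition in \cite[Theorem 1.3]{CIOS3} cannot be deleted without changing the conclusion.

\begin{ex}\label{finiteF}
Let $G\in\WR(\mathbb Z,B)$ have property (T), with $B$ non-elementary hyperbolic. Let $F$ be a nontrivial finite group. The group $D=(B\times F)*\mathbb Z$ is hyperbolic and ICC. Let $F$ act trivially on $\mathbb Z^{(B)}$. Then $\delta_b\mapsto\sum_{f\in F}\delta_{(b,f)}$ is an injective map of $(B\times F)$-modules $\mathbb Z^{(B)}\to\mathbb Z^{(D)}$. Pushing the extension $G\times F$ forward along it gives an extension $H_1$ of $B\times F$ by $\mathbb Z^{(D)}$ which contains $G\times F$. The group
$$H=H_1*_{\mathbb Z^{(D)}}(\mathbb Z^{(D)}\rtimes\mathbb Z)\in\WR(\mathbb Z,D)$$
belongs to $\mathcal C_1$. With $p=|F|^{-1}\sum_{f\in F}v_f$, the map $u_g\mapsto v_gp$ embeds $\LL(G)$ into $p\LL(H)p$, and $\tau(p)=1/|F|$.
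\end{ex}

\section{Preliminaries on von Neumann algebras}

\subsection{Projective representations and traces}

By an \emph{$L$-space} we mean a separable Hilbert space $\K$ with a projective unitary representation of the group $L$. Conjugation gives an ordinary action $x\mapsto l\cdot x$ of $L$ on $\mathbb B(\K)$. Most arguments below use only this action, which is why cocycles cause no difficulty. For $K<L$, let $\M_K\subset\mathbb B(\K)$ be the algebra of $K$-fixed operators.

A \emph{$K$-window} is an operator $e\geq0$ with $\sum_{k\in K}k\cdot e=1$. A window exists exactly when $\K$ is a normal module over the corresponding twisted group von Neumann algebra of $K$. In that case the canonical normal faithful semifinite trace of $\M_K$ is
$$\Tr_K(x)=\Tr(e^{1/2}xe^{1/2}),$$
for any choice of $e$. We say that $\K$ is \emph{finite over $K$} if there is a $K$-window and the von Neumann dimension $\Tr_K(1)$ is finite. Windows are assumed to exist whenever traces are mentioned.

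For $K_0<K$ and $x\in(\M_{K_0})_+$, put
$$\Psi_{K/K_0}(x)=\sum_{k\in K/K_0}k\cdot x.$$
This is an operator valued weight to $\M_K$, and $\Tr_K\circ\Psi_{K/K_0}=\Tr_{K_0}$. The last formula holds because the sum of the $k^{-1}\cdot e$ over a transversal of $K/K_0$ is a $K_0$-window. We extend $\Psi_{K/K_0}$ linearly to the $\LL^1$-spaces.

\begin{rem}\label{cut}
Let $x\in(\M_{K_0})_+$ have finite trace. Then $a=\Psi_{K/K_0}(x)$ lies in $\LL^1(\M_K)$ and $x\leq a$. Put $r_l=1_{[1/l,l]}(a)$. Then $r_lxr_l\to x$ strongly and $\Psi_{K/K_0}(r_lxr_l)$ is bounded. Also, $a^{-1/2}xa^{-1/2}$ defines a positive contraction whose image under $\Psi_{K/K_0}$ is the support projection of $a$.
\end{rem}

\begin{lem}\label{HB}
Let $\K$ be finite over $K$ and let $K_0\lhd K$. Let $\B\subset\M_{K_0}$ be a $K$-invariant von Neumann subalgebra on which $\Tr_{K_0}$ is semifinite. Then there is $e\in\B_+$ with $\Psi_{K/K_0}(e)=1$. If $e'$ is another such element, then $e-e'$ lies in the closed linear span of $\{k\cdot y-y\mid k\in K,\ y\in\LL^1(\B)\}$ in $\LL^1(\B)$.
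\end{lem}

\begin{proof}
For existence, apply Remark \ref{cut} to an element of $\B_+$ with finite trace and full support. The annihilator of the span is $\B\cap\M_K$. For $a$ in this algebra, $\Tr_{K_0}(ae)=\Tr_K(a)=\Tr_{K_0}(ae')$. Now apply the Hahn--Banach theorem.
\end{proof}

A \emph{block} of an $L$-space is a nonzero projection whose $L$-translates are pairwise equal or orthogonal. An $L$-space is \emph{standard} if it is an orthogonal sum of finite dimensional subspaces permuted by $L$. By maximality, this holds as soon as every nonzero closed invariant subspace has a block of finite rank.

\begin{lem}\label{blocks}
Let $\HH$ be a $(G\times H)$-space which is finite over $H$, and let $K\lhd H$. Let $q\in\M_K$ be a block with $\Tr_K(q)<\infty$. Let $\Sigma<G\times H$ be its stabilizer and $G_0$ the image of $\Sigma$ in $G$. Then $[\Sigma\cap H:K]$ and $[G:G_0]$ are finite. The value of $\Tr_H$ on the sum of the distinct translates of $q$ is $[G:G_0]\Tr_K(q)/[\Sigma\cap H:K]$.
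\end{lem}

\begin{proof}
Let $\bar q$ be the sum of the distinct $H$-translates of $q$. Then $\Psi_{H/K}(q)=[\Sigma\cap H:K]\,\bar q$, and $\bar q$ is a block for $G$ with stabilizer $G_0$. Apply $\Tr_H$.
\end{proof}

\subsection{Intertwining and relative amenability}

Let $K_0<K$ and let $\PP\subset\M_K$ be a von Neumann subalgebra. We denote by $z(\PP,K_0)$ the join of the $\Tr_{K_0}$-finite projections in $\PP'\cap\M_{K_0}$. If $K_0$ is normal in $K$, this projection belongs to $\M_K$ and commutes with the normalizer of $\PP$ in $\M_K$.

\begin{lem}\label{meet}
\begin{enumerate}
\item[(a)] If $K_1,K_2<K$ satisfy $K=K_1K_2$ and $z(\PP,K_1)=z(\PP,K_2)=1$, then $z(\PP,K_1\cap K_2)=1$.
\item[(b)] If $\PP_1,\PP_2\subset\M_K$ commute and $z(\PP_1,K_0)=z(\PP_2,K_0)=1$, then $z(\PP_1\vee\PP_2,K_0)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $x\in(\PP'\cap\M_{K_1})_+$ be such that $\Psi_{K/K_1}(x)$ is bounded. Let $y\in\PP'\cap\M_{K_2}$ be a projection of finite trace. Since $K_2/(K_1\cap K_2)=K/K_1$,
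$$\Tr_{K_1\cap K_2}(yxy)=\Tr_{K_2}(y\Psi_{K/K_1}(x)y)<\infty.$$
By Remark \ref{cut} the operators $x$ have trivial common kernel. So do the projections $y$, and hence so do the operators $yxy$.

(b) The trace is semifinite on $\PP_2'\cap\M_{K_0}$, so there is a normal trace preserving conditional expectation $E$ onto this algebra. It is $\PP_1$-bimodular. If $q_l\in\PP_1'\cap\M_{K_0}$ are projections of finite trace increasing to $1$, then the $E(q_l)$ have finite trace, commute with $\PP_1\vee\PP_2$ and increase to $1$.
\end{proof}

Now let $\K=p(\mathbb C^m\otimes\ell^2K)$, where $p\in\mathbb M_m(\LL_\nu(K))$ and $k$ acts by $\xi\mapsto\xi v_k^*$. Then $\M_K=p\mathbb M_m(\LL_\nu(K))p$, and $\M_{K_0}$ is the corresponding corner of the basic construction for $\LL_\nu(K_0)\subset\LL_\nu(K)$. By Popa's criterion \cite[Theorem 2.1]{Po03}, we have $\PP\prec\LL_\nu(K_0)$ if and only if $z(\PP,K_0)\neq0$, and $\PP\prec^{\rm s}\LL_\nu(K_0)$ if and only if $z(\PP,K_0)=1$.

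Following \cite{OP07}, we say that $\PP$ is \emph{amenable relative to $K_0$} if $\Tr_K$ extends to a $\PP$-central positive functional on $\M_{K_0}$. By the Cauchy--Schwarz inequality, it suffices that the extension be invariant under conjugation by a group of unitaries generating $\PP$.

\begin{thm}[\cite{PV12}]\label{PV}
Assume that $K_0\lhd K$ and that $K/K_0$ is weakly amenable and bi-exact. Let $\PP\subset\M_K$ be amenable relative to $K_0$, and put $z=z(\PP,K_0)$. Then $\mathcal N_{\M_K}(\PP)''(1-z)$ is amenable relative to $K_0$.
\end{thm}

In \cite[Theorem 1.4]{PV12} this dichotomy is proved for tracial crossed products by $K/K_0$. The form above follows by the usual reduction (see \cite[Section 3]{CIK13}). Put $M=\mathbb M_m(\LL_\nu(K))$ and $Q=\mathbb M_m(\LL_\nu(K_0))$. Embed $M$ into $\widetilde M=M\bt\LL(K/K_0)$, the crossed product by the trivial action, via $v_k\mapsto v_k\otimes u_{kK_0}$. This sends $Q$ into $M\otimes1$, and the $M$-$(M\otimes1)$-bimodule $\LL^2(\widetilde M)$ is $\LL^2(M)\otimes_Q\LL^2(M)$. Hence a subalgebra of $M$ intertwines into $Q$, or is amenable relative to $Q$, exactly when its image has that property with respect to $M\otimes1$.

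\subsection{A deformation by random subsets}\label{deform}

For an integer $r\geq2$, let $\beta_r$ be the law of the random set $S\subset I$ which omits each point independently with probability $1/r$. We use two facts about this measure.
\begin{itemize}
\item The space $\LL^2(2^I,\beta_r)$ has a real orthonormal product basis $(w_F)$ indexed by the finite sets $F\subset I$. We have $w_\emptyset=1$, and permutations of $I$ permute this basis in the natural way.
\item Colour the points of $I$ independently and uniformly with $r$ colours, and let $S_j$ be the complement of the $j$-th colour class. Then each $S_j$ has law $\beta_r$.
\end{itemize}

Let $K$ and $L$ be subgroups of a group which acts projectively on $\K$. Assume that $L$ normalizes $K$ and acts on $I$. Suppose that we are given finite sets $F_k\subset I$, $k\in K$, such that $F_{lkl^{-1}}=lF_k$ and such that $K_S=\{k\in K\mid F_k\subset S\}$ is a subgroup for every $S\subset I$. The bounded measurable fields $S\mapsto x_S\in\M_{K_S}$ form a von Neumann algebra with trace $\int\Tr_{K_S}(x_S)\,d\beta_r(S)$. Let $\mathcal L_r$ be its $\LL^2$-space. It is an $\M_K$-bimodule, and $(l\cdot\xi)_{lS}=l\cdot\xi_S$ defines a unitary representation of $L$ on it.

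Fix a $K$-window $e$ and put $e_S=\sum_{k\in K_S}k\cdot e$. For $x\in\M_K\cap\LL^2(\M_K)$ define
$$V_r(x)=(xe_S)_{S\subset I}.$$

\begin{lem}\label{noise}
The map $V_r$ is a left $\M_K$-modular contraction into $\mathcal L_r$. For all $x$ and all $l\in L$, we have $\|V_r(x)\|\to\|x\|_2$ and $\|l\cdot V_r(x)-V_r(l\cdot x)\|\to0$ as $r\to\infty$.
\end{lem}

\begin{proof}
For any $K$-window $e'$ and $y\in\M_{K_S}$ we have $\Tr_{K_S}(ye'_Sy^*)=\Tr(ye'y^*)$. Since $0\leq e_S\leq1$, this gives $\|xe_S\|_2\leq\|x\|_2$. It also shows that the Hilbert--Schmidt norm of $xe_Se'^{1/2}$ is at most $\|x\|_2$. By polarization,
$$\langle xe_S,xe'_S\rangle_{\LL^2(\M_{K_S})}=\langle xe_Se'^{1/2},xe'^{1/2}\rangle_{\rm HS}.$$
When $S\to I$ in the product topology, $e_S\to1$ strongly. Hence $xe_Se'^{1/2}\to xe'^{1/2}$ weakly in the Hilbert--Schmidt operators, and the inner product above tends to $\|x\|_2^2$. It follows that $\|xe_S\|_2\to\|x\|_2$ and $\|xe_S-xe'_S\|_2\to0$.

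The measures $\beta_r$ converge to the point mass at $I$, so the same limits hold in $\mathcal L_r$. Finally, $l\cdot V_r(x)=((l\cdot x)e'_S)_S$ for the window $e'=l\cdot e$.
\end{proof}

\section{Rigidity for modules of finite dimension}

In this section we prove the result which supplies the last step of the proof of Theorem \ref{main}.

\begin{thm}\label{modules}
Let $L$ be a group with a normal subgroup $N=\bigoplus_{i\in I}C_i$. Suppose that $L/N$ acts on $I$ with infinite orbits and that $lC_il^{-1}=C_{li}$ for all $l\in L$, $i\in I$. If $L/N$ has property (T), then every $L$-space which is finite over $N$ is standard.
\end{thm}

Theorem \ref{modules} plays the part of the $2$-cohomology theorem of Jiang \cite{Ji15} and its refinement \cite[Theorem 4.1]{CIOS3}, which concern abelian $N$. As in those papers and in \cite{IPV10}, the idea is to apply a rigidity argument of Popa's type to a tensor square.

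For $K<L$ we write $\Delta K$ for the diagonal copy of $K$ in $L\times L$. The next lemma is related to the height criterion \cite[Theorem 3.1]{IPV10}. Its last step obtains an abelian algebra with finite rank atoms from two commuting operators that share a tensor slot. This device appears in \cite[Section 1.3]{OAI26}.

\begin{lem}\label{recognition}
Let $N,K\lhd L$, and assume that $L$ has only infinite orbits on the set of $K$-conjugacy classes in $N\setminus\{1\}$. Let $\K$ be an $L$-space which is finite over $N$ and over $K$. Suppose that there is a nonzero $\Delta L$-invariant operator $x\geq0$ on $\K\otimes\K$ with $\Tr_{\Delta K}(x)<\infty$. Then $\K$ has a block of finite rank.
\end{lem}

\begin{proof}
Let $\mathcal D=\M_{\Delta L}\subset\mathbb B(\K\otimes\K)$. For $y\in\mathcal D_+$ put
$$\Psi(y)=\Psi_{(N\times N)/\Delta N}(y)=\sum_{c\in N}(1,c)\cdot y.$$
Consider the three conditions
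$$\text{(1) }\Tr_{\Delta K}(y)<\infty,\qquad\text{(2) }\Tr_{\Delta N}(y)<\infty,\qquad\text{(3) }\Psi(y)\text{ is bounded}.$$
We first check that the join of the supports of the elements of $\mathcal D_+$ satisfying a given condition is the same for all three. If $e$ is a $K$-window on $\K$, then $e\otimes1$ is a $\Delta K$-window. Thus $\Tr_{\Delta K}(y)=\Tr_K(b)$, where $b=(\id\otimes\Tr)(y)$, and likewise $\Tr_{\Delta N}(y)=\Tr_N(b)$. If either number is finite, the $L$-invariant projections $r_j=1_{[0,j]}(b)$ increase to $1$. The operators $(r_j\otimes1)y(r_j\otimes1)$ then satisfy both (1) and (2) and converge strongly to $y$. Next, (3) implies (2), and by Remark \ref{cut} every $y$ satisfying (2) is a strong limit of elements of $\mathcal D_+$ satisfying (3).

Denote the common join by $E$. It is a nonzero projection in $\mathcal D$, and it is invariant under the flip. Put $E_c=(1,c)\cdot E$ for $c\in N$.

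\emph{The projections $E_c$ are pairwise orthogonal.} Let $x$ satisfy (1) and let $y$ satisfy (3). For a $K$-conjugacy class $O\subset N$, put $y_O=\sum_{c\in O}(1,c)\cdot y\in\M_{\Delta K}$. The function $O\mapsto\Tr_{\Delta K}(x^{1/2}y_Ox^{1/2})$ is nonnegative, summable and $L$-invariant. So it vanishes for $O\neq\{1\}$. Hence $EE_c=0$ for all $c\neq1$.

\emph{On $\K^{\otimes3}$, the projections $E_{12}$ and $E_{13}$ commute.} Let $y$ satisfy (3) and put
$$Y=\sum_{c\in N}(E_c)_{13}\,y_{12}\,(E_c)_{13}.$$
This operator is invariant under the diagonal action of $L$ and under $1\times1\times N$. Moreover, $\sum_{c}(1,c,1)\cdot Y\leq\|\Psi(y)\|$. Therefore $Y\in\mathbb B(\K\otimes\K)\bt\M_N$, and $Y'=(\id\otimes\id\otimes\Tr_N)(Y)$ is an element of $\mathcal D_+$ satisfying (3). So $Y'$ is supported in $E$. As $\Tr_N$ is faithful, $Y$ is supported in $E_{12}$. The term $c=1$ gives $y_{12}E_{13}(1-E_{12})=0$. Letting $y$ vary we obtain $E_{12}E_{13}(1-E_{12})=0$, as claimed.

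It follows that the slices $(\id\otimes\phi)(E)$, $\phi\in\mathbb B(\K)_*$, generate an abelian von Neumann algebra $\A$. This algebra is $L$-invariant, and flip invariance gives $E\in\A\bt\A$. Write $\A=\LL^\infty(W)$ and view $E$ as a subset of $W\times W$. By Fubini's theorem and the orthogonality of the $E_c$, some section of $E$ is a nonzero projection $q\in\A$ for which the $c\cdot q$, $c\in N$, are pairwise orthogonal. Then
$$\Tr(q)=\Tr_N\Big(\sum_cc\cdot q\Big)\leq\Tr_N(1)<\infty.$$
So $\A$ has a minimal projection of finite rank, and this projection is a block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modules}]
Let $\K\neq0$ be an $L$-space which is finite over $N$. It suffices to find a block of finite rank. Elements which are conjugate in $N$ have the same support, and every nonempty finite subset of $I$ has an infinite $L$-orbit. So Lemma \ref{recognition}, with both normal subgroups equal to $N$, applies once we construct the operator $x$.

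We apply Section \ref{deform} to $\K\otimes\K$, the group $K=N\times N$, the diagonal action of $L$, and the subgroups
$$K_S=\{(c,c')\in N\times N\mid c_i=c'_i\text{ for all }i\notin S\}.$$
Since $\Delta N\subset K_S$, the representation of $L$ on $\mathcal L_r$ factors through $L/N$. By Lemma \ref{noise} the vectors $V_r(1)$ are almost invariant, with norms bounded away from $0$ for large $r$. Property (T) gives an integer $r$ and a nonzero invariant vector in $\mathcal L_r$. Taking a spectral projection of its absolute value, we obtain a nonzero field of projections $q_S\in\M_{K_S}$ with $q_{lS}=l\cdot q_S$ and $\int\Tr_{K_S}(q_S)\,d\beta_r(S)<\infty$.

Put $a_S=\Psi_{K/K_S}(q_S)$. Then $(a_S^{1/2})_S$ is an $L$-invariant vector in $\LL^2(2^I,\beta_r)\otimes\LL^2(\M_K)$. The norms of its coefficients in the basis $(w_F)$ are square summable and constant on $L$-orbits, so they vanish for $F\neq\emptyset$. Thus $a_S$ is almost everywhere equal to a nonzero $L$-invariant element $a$.

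Let $z\in\M_K$ be the support of $a$, and put $x_S=a^{-1/2}q_Sa^{-1/2}$. Write $N_T=\bigoplus_{i\in T}C_i$. The group $1\times N_{I\setminus S}$ is a transversal for $K/K_S$, so Remark \ref{cut} gives
\begin{equation}\label{povm}
x_S\in\M_{K_S},\qquad x_{lS}=l\cdot x_S,\qquad\sum_{c\in N_{I\setminus S}}(1,c)\cdot x_S=z.
\end{equation}

Colour $I$ at random with $r$ colours. Let $T_1,\dots,T_r$ be the colour classes and put $x_j=x_{I\setminus T_j}$. Define
$$y=x_r^{1/2}\cdots x_2^{1/2}\,x_1\,x_2^{1/2}\cdots x_r^{1/2}.$$
For $j\neq j'$, the operator $x_j$ is fixed by $1\times N_{T_{j'}}$. We sum the translates of $y$ over $1\times N_{T_1}$, then over $1\times N_{T_2}$, and so on. Using \eqref{povm} and $x_j\leq z$ at each stage, we get $\sum_{c\in N}(1,c)\cdot y=z$.

Let $x$ be the expectation of $y$ over the colouring. Then $x$ is $\Delta L$-invariant and $\Psi_{K/\Delta N}(x)=z$. Hence $0<\Tr_{\Delta N}(x)=\Tr_K(z)<\infty$, as required.
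\end{proof}

\section{Rigidity for embeddings into wreath-like product algebras}

We fix the following notation for this section. Let $H=H_1\times\cdots\times H_n$, where $H_k\in\mathcal C_*$ is a wreath-like product corresponding to an action $D_k\ca I_k$. Put
$$D=D_1\times\cdots\times D_n,\qquad I=I_1\sqcup\cdots\sqcup I_n,\qquad N_S=\bigoplus_{i\in S}C_i,\qquad N=N_I,$$
so that $H/N=D$. Let $\chi_k\colon H\to D_k$ be the quotient map, $K_k$ its kernel, and $\widehat H_k=\prod_{j\neq k}H_j$.

Let $\nu\in Z^2(H,\mathbb T)$ and $\HH=p(\mathbb C^m\otimes\ell^2H)$, so that $\M_H=p\mathbb M_m(\LL_\nu(H))p$. Let $G$ be a property (T) group and $\pi\colon G\to\mathcal U(\M_H)$ a projective representation. Then $\HH$ is a $(G\times H)$-space.

We call $\pi$ \emph{nondegenerate} if $\pi(G)''\nprec\LL_\nu(K_k)$ for every $k$. Following the terminology of \cite{DV24}, a subalgebra $\PP\subset\M_H$ is \emph{coarse} if $\HH$ is a normal module over $\PP\bt\LL_\nu(\widehat H_k)^{\rm op}$ for every $k$. When $n=1$, every subalgebra is coarse.

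\begin{thm}\label{rigembed}
Assume that $\pi$ is nondegenerate and that one of the following holds.
\begin{enumerate}
\item[(i)] $\pi(G)$ normalizes a diffuse coarse von Neumann subalgebra $\PP\subset\M_H$ which is amenable relative to every $K_k$.
\item[(ii)] $G$ satisfies $(\ast)$, and $\pi$ extends to a normal representation of a twisted group algebra $\LL_\mu(G)$ with coarse image.
\end{enumerate}
Then the $(G\times H)$-space $\HH$ is standard.
\end{thm}

Note that (i) involves no assumption on the traces of the unitaries $\pi(g)$. We need two lemmas.

\begin{lem}\label{nondeg}
Assume that $\pi$ is nondegenerate, and let $1\leq k\leq n$.
\begin{enumerate}
\item[(a)] There is no nonzero $G$-invariant positive functional on $\M_{K_k}$.
\item[(b)] Let $K_k<K<H$ with $K/K_k$ amenable. If $y\in(\M_K)_+$ is $G$-invariant and $\Psi_{H/K}(y)$ is bounded, then $y=0$.
\item[(c)] The stabilizer of any block of $\HH$ has nonamenable image in $D_k$. In particular, its orbits on $I_k$ are infinite.
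\end{enumerate}
\end{lem}

\begin{proof}
(a) Given such a functional, Day's convexity argument and the Powers--St\o rmer inequality produce almost $G$-invariant unit vectors in $\LL^2(\M_{K_k})$. By property (T) there is a nonzero invariant vector. So $z(\pi(G)'',K_k)\neq0$, a contradiction.

(b) Averaging over $K/K_k$ with an invariant mean gives a conditional expectation $E\colon\M_{K_k}\to\M_K$. It is $G$-equivariant because $\pi(G)\subset\M_K$. Since $\Tr_K(y)<\infty$, we may apply (a) to the functional $\Tr_K(yE(\cdot))$.

(c) Let $q$ be a block, and let $K<H$ be the preimage of the image of its stabilizer in $D_k$. Let $y$ be the join of the $(G\times K)$-translates of $q$. The projections $h\cdot y$, $h\in H/K$, are pairwise orthogonal. By (b), $K/K_k$ is not amenable.
\end{proof}

The second lemma is a relative solidity result. For abelian and amenable bases, compare \cite[Corollary 4.7]{CIOS1} and \cite{CY26}.

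\begin{lem}\label{solid}
Let $\mathcal U$ be a group of unitaries in $\M_H$ such that $\PP=\mathcal U''$ is diffuse, amenable and coarse. Let $\mathcal V$ be the group of unitaries in $\M_H$ which commute up to a scalar with each element of $\mathcal U$. Then $\mathcal V''$ is amenable relative to every $K_k$.
\end{lem}

\begin{proof}
Fix $k$ and put $z=z(\PP,K_k)$. Since $\mathcal V$ normalizes $\PP$, Theorem \ref{PV} gives the conclusion on $(1-z)\HH$. We may therefore assume that $z=1$. Then $\Tr_{K_k}$ is semifinite on $\B=\PP'\cap\M_{K_k}$. As $\PP$ is diffuse, there is a sequence $u_j\in\mathcal U$ which converges weakly to $0$.

Let $\widetilde\HH=\mathbb C^m\otimes\ell^2H$, and let $\widetilde\M$ be the commutant of $K_k$ on $\widetilde\HH$. The algebra $\ell^\infty(H_k)$, and hence $\ell^\infty(D_k)$, acts on $\widetilde\HH$ by multiplication. The algebra $\widetilde\M$ is generated by $\mathbb M_m(\mathbb C)$, the left multiplication operators $v_a$ for $a\in H$, and $\ell^\infty(D_k)$.

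Consider the vectors $\xi=q\xi_0$, where $q\in\B$ is a projection of finite trace and $\xi_0$ is a standard basis vector of $\widetilde\HH$. They are total in $\HH$ and satisfy
\begin{equation}\label{uniform}
\|Tu_j\xi\|\leq\|Tu_jq\|_2=\|Tq\|_2\quad\text{for all }T\in\widetilde\M\text{ and all }j.
\end{equation}
Let $\mathcal J\subset\ell^\infty(H_k)$ be the ideal of functions which vanish at infinity on each coset of $N_{I_k}$. We claim that
\begin{equation}\label{escape}
\|fu_j\xi\|\to0\quad\text{for all }f\in\mathcal J,\ \xi\in\HH.
\end{equation}
By \eqref{uniform} we may assume that $f$ is supported on finitely many cosets, and then that $f$ is the indicator of a point. In this case $Y=pfp$ is an element of $\M_{\widehat H_k}$ of finite trace. By coarseness, $\M_{\widehat H_k}$ is a corner of $\mathbb B(\LL^2(\PP)\otimes\ell^2)\bt\LL_\nu(\widehat H_k)$, with $u_j$ acting on $\LL^2(\PP)$. Approximating in $\LL^2$ by tensors whose first leg has finite rank, we get $\Tr_{\widehat H_k}(u_jXu_j^*Y)\to0$ for all $X\in\LL^2(\M_{\widehat H_k})$. As $Y$ is bounded, this also holds for $X\in\LL^1(\M_{\widehat H_k})$. Taking for $X$ the density of the vector functional of $\xi$ proves \eqref{escape}.

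Since the stabilizers are amenable, there is a $D_k$-equivariant family $(\mathfrak m_i)_{i\in I_k}$ of means on $D_k$. Let $\zeta$ be given by Lemma \ref{weights} for $H_k$. Define a unital positive map $\Theta\colon\ell^\infty(D_k)\to\ell^\infty(H_k)$ by
$$\Theta(f)(s)=\sum_i\zeta(s)(i)\,\mathfrak m_i(f).$$
For $a,h\in H$, Lemma \ref{weights} gives $[\Theta(f),v_a]\in v_a\mathcal J$ and $h\cdot\Theta(f)-\Theta(\chi_k(h)\cdot f)\in\mathcal J$. By \eqref{escape},
\begin{equation}\label{commutator}
\langle[\Theta(f),T]u_j\xi,u_j\xi'\rangle\to0\qquad(\xi,\xi'\in\HH)
\end{equation}
for all $T$ in a weakly dense $*$-subalgebra of $\widetilde\M$. Kaplansky's density theorem and \eqref{uniform} extend \eqref{commutator} to all $T\in\widetilde\M$.

Let $\Phi(f)\in\mathbb B(\HH)$ be the weak limit of $u_j^*\Theta(f)u_j$ along a free ultrafilter. The map $\Phi$ is unital and positive. By \eqref{escape} it is $H$-equivariant, so it takes values in $\M_{K_k}$. By \eqref{commutator} its values commute with $\B$ and with $\mathcal V$.

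Take $f^l_d$ as in \eqref{exact} for $D_k$, and define $J_l\colon\LL^1(\B)\to\LL^1(\M_{K_k})$ by
$$J_l(y)=\sum_{d\in D_k}d^{-1}\cdot\big(\Phi(f^l_d)y\big).$$
This map is positive, commutes with conjugation by $\mathcal V$, and satisfies $\Psi_{H/K_k}\circ J_l=\Psi_{H/K_k}$. In particular it preserves the trace, so the $J_l$ are uniformly bounded. For $y\geq0$ and $s\in D_k$,
$$\|J_l(s\cdot y)-J_l(y)\|_1\leq\sum_d\Tr_{K_k}\big(\Phi(|s^{-1}\cdot f^l_{sd}-f^l_d|)y\big)\longrightarrow0.$$

Choose $e\in\B_+$ with $\Psi_{H/K_k}(e)=1$. For $v\in\mathcal V$, the element $vev^*\in\B_+$ has the same property. Lemma \ref{HB} now gives $\|vJ_l(e)v^*-J_l(e)\|_1\to0$. The functionals $\Tr_{K_k}(J_l(e)\,\cdot)$ all extend $\Tr_H$, and any weak$^*$ cluster point of them is $\mathcal V$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigembed}]
We first show that (ii) implies (i). Let $A\lhd G$ be as in $(\ast)$. The algebra $\PP=\pi(A)''$ is diffuse, coarse and normalized by $\pi(G)$. By weak$^*$ compactness, it suffices to show that $\pi(A_0)''$ is amenable relative to $K_k$ for every finitely generated $A_0<A$. This is clear if $A_0$ is amenable.

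Otherwise the centralizer $A_1$ of $A_0$ in $G$ is infinite. Taking commutators of $\pi(A_1)$ with $\pi(A_0)$ gives a homomorphism $A_1\to\mathrm{Hom}(A_0,\mathbb T)$. If its kernel is infinite, then $\pi(A_0)$ commutes with a diffuse abelian subalgebra of $\pi(G)''$, and we apply Lemma \ref{solid} to the unitary group of this subalgebra. If the kernel is finite, then $A_1$ is amenable, and we apply the lemma to $\mathcal U=\mathbb T\pi(A_1)$.

From now on we assume (i). The proof proceeds through four claims.

\begin{claim}\label{abelian}
There is a unital, abelian, $(G\times H)$-invariant von Neumann subalgebra $\A\subset\M_N$ on which $\Tr_N$ is semifinite.
\end{claim}

\begin{proof}[Proof of Claim \ref{abelian}]
Let $\PP^c=\PP'\cap\M_H$. Applying Lemma \ref{solid} to a diffuse abelian subalgebra of $\PP$, we see that $\PP^c$ is amenable relative to every $K_k$. Both $\PP$ and $\PP^c$ are normalized by $\pi(G)$. Theorem \ref{PV} and Lemma \ref{nondeg}(a) give $z(\PP,K_k)=z(\PP^c,K_k)=1$ for all $k$. By Lemma \ref{meet}, the algebra $\mathcal R=\PP\vee\PP^c$ satisfies $z(\mathcal R,N)=1$.

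Thus $\Tr_N$ is semifinite on the $(G\times H)$-invariant algebra $\B=\mathcal R'\cap\M_N$. Let $\A$ be the center of $\B$. Since $\B\cap\M_H\subset\PP^c\subset\mathcal R$, we have $\B\cap\M_H\subset\A$.

Write $\Psi=\Psi_{H/N}$. For a projection $q\in\B$ of finite trace, the spectral projections of $\Psi(q)$ are central in $\B$. So the projections $q\in\B$ with $\Psi(q)$ bounded have join $1$. It suffices to show that the central support of each such $q$ has finite trace.

Suppose that $y_1,\dots,y_l\in\B$ satisfy $y_i^*y_j=\delta_{ij}q'$ for a nonzero projection $q'\leq q$. For $a\in\B\cap\M_H$ we have $\Tr_N(ay_iy_j^*)=\Tr_N(ay_j^*y_i)$, because $a$ is central. Hence $\Psi(y_iy_j^*)=\delta_{ij}\Psi(q')$. The positive matrix $X=[y_iy_j^*]$ has norm $l$ and satisfies $X\leq(\id\otimes\Psi)(X)$. Therefore $l\leq\|\Psi(q)\|$.

Fix an integer $l>\|\Psi(q)\|$. By the last paragraph and the comparison theorem in $\mathbb M_l(\B)$, the central support of $q$ is subequivalent to the direct sum of $l$ copies of $q$. So it has finite trace.
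\end{proof}

We next show that $\A$ contains a block of finite trace. Write $\A=\LL^\infty(\Omega,\sigma)$, where $\Omega$ is a standard Borel space, $\sigma$ is the $\sigma$-finite measure given by $\Tr_N$, and $G\times D$ acts by measure preserving Borel automorphisms. By Lemma \ref{HB}, after removing an invariant null set there is an integrable Borel function $\varphi\geq0$ with
$$\sum_{d\in D}\varphi(d\omega)=1\quad\text{for every }\omega\in\Omega.$$

We apply Section \ref{deform} with $K=N$, $K_S=N_S$ and $L=G\times H$, where $G$ acts trivially on $I$. The $\A$-bimodule $\mathcal L_r$ carries a projection valued measure $P_r$ on $\Omega\times\Omega$. The family of $P_r$-null sets is invariant under the diagonal action of $G\times D$. It is also invariant under the flip, as one sees by taking adjoints in $\mathcal L_r$.

\begin{claim}\label{coupling}
For some $r$ there is a symmetric $(G\times D)$-invariant measure $\lambda$ on $\Omega\times\Omega$ which vanishes on $P_r$-null sets and whose marginals equal $a\sigma$, for a $(G\times D)$-invariant function $a\geq0$ with $\int a\varphi\,d\sigma=1$.
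\end{claim}

\begin{proof}[Proof of Claim \ref{coupling}]
For integrable $f\in\A_+$, define a finite measure on $\Omega\times\Omega$ by
$$\lambda_r^f=\langle P_r(\cdot)V_r(f^{1/2}),V_r(f^{1/2})\rangle.$$
Since $V_r$ is left $\A$-modular, $d\lambda_r^{f'}=((f'/f)\otimes1)\,d\lambda_r^f$ whenever $0\leq f'\leq f$. So $f\mapsto\lambda_r^f$ extends to a linear contraction from $\LL^1(\Omega)$ to the measures with the total variation norm. By Lemma \ref{noise}, $\|\lambda_r^\varphi\|\to\|\varphi\|_1>0$, and
$$\|\gamma_*\lambda_r^f-\lambda_r^{\gamma\cdot f}\|\to0\quad\text{for all }f\in\LL^1(\Omega),\ \gamma\in G\times D.$$

Let $\mathcal I$ be the $\sigma$-algebra of $D$-invariant Borel subsets of $\Omega\times\Omega$. For $d\in D$, the restriction of $\lambda_r^{d\cdot f-f}$ to $\mathcal I$ tends to $0$ in norm. By Lemma \ref{HB}, so does the restriction of $\lambda_r^{g\cdot\varphi-\varphi}$ for every $g\in G$. Hence the measures $\lambda_r^\varphi|_{\mathcal I}$ are almost $G$-invariant in norm. The square roots of their densities are almost invariant vectors in the Koopman representations of $G$ associated with the measure classes of $P_r|_{\mathcal I}$. By property (T), for some $r$ there is a nonzero finite $G$-invariant measure $\lambda_0$ on $\mathcal I$ which vanishes on $P_r$-null sets.

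Define a Borel measure $\lambda_1$ on $\Omega\times\Omega$ by
$$\int f\,d\lambda_1=\int\sum_{d\in D}f(d\omega,d\omega')\,d\lambda_0.$$
It is $(G\times D)$-invariant and vanishes on $P_r$-null sets. Both of its marginals are invariant and absolutely continuous with respect to $\sigma$, and both give $\varphi$ the integral $\|\lambda_0\|$. We take for $\lambda$ a suitable multiple of the sum of $\lambda_1$ and its flip.
\end{proof}

Put $\sigma'=a\sigma$. The measure $\lambda$ defines a self-adjoint Markov operator $T$ on $\LL^2(\Omega,\sigma')$ by $\langle Tf',f\rangle=\int\bar f\otimes f'\,d\lambda$.

\begin{claim}\label{fixed}
The operator $T$ has a nonzero fixed vector.
\end{claim}

\begin{proof}[Proof of Claim \ref{fixed}]
Suppose not. Then $((1+T)/2)^j\to0$ strongly. These operators correspond to symmetric $(G\times D)$-invariant measures $\lambda^{(j)}$ on $\Omega\times\Omega$ with marginals $\sigma'$. Let $(\omega,\omega',x)$ be a random point of $\Omega\times\Omega\times D$ with law
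$$\varphi(\omega)\varphi(x^{-1}\omega')\,d\lambda^{(j)}(\omega,\omega')\,dx,$$
where $dx$ is counting measure. Write $\mathbb E_j$ for the expectation. By $D$-invariance, both $\omega$ and $x^{-1}\omega'$ have law $\varphi\sigma'$. The probability that $x=d$ equals $\langle((1+T)/2)^j(d\cdot\varphi),\varphi\rangle$, which tends to $0$. So $x\to\infty$ in probability as $j\to\infty$.

Fix a free ultrafilter $\mathfrak u$ on $\mathbb N$ and maps $\eta_k$ as in \eqref{biexact} for the groups $D_k$. For $f\in(\A\cap\M_{K_k})_+$ put
$$\psi_k(f)=\lim_F\lim_{j\to\mathfrak u}\mathbb E_j\Big[1_{\{x_k\notin F\}}\sum_{s\in D_k}\eta_k(x_k)(s)f(s^{-1}\omega)\Big].$$
The outer limit is a decreasing limit over the finite sets $F\subset D_k$. Each $\psi_k$ is a positive functional. Since $x\to\infty$ in probability, $\sum_k\psi_k(1)\geq1$.

We check that $\psi_k$ is invariant under every $g\in G$. Given $(\omega,\omega',x)$, choose $b,b'\in D$ independently with probabilities $\varphi(bg\omega)$ and $\varphi(b'gx^{-1}\omega')$. The laws of $b$ and of $b'$ do not depend on $j$. The triple
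$$(\omega_1,\omega_1',x')=(bg\omega,\ bg\omega',\ bxb'^{-1})$$
has the same law as $(\omega,\omega',x)$. Indeed, the two new weights are $\varphi(\omega_1)$ and $\varphi(x'^{-1}\omega_1')$, the measure $\lambda^{(j)}$ is invariant, and the two old weights sum to $1$ over $x$ and then over $b$.

We compute $\psi_k(f)$ using the new triple. Outside an event of arbitrarily small probability, uniformly in $j$, the elements $b$ and $b'$ lie in a fixed finite set. On this event, the conditions $x'_k\notin F$ and $x_k\notin F$ differ only when $x_k$ lies in a finite set which avoids any given finite set once $F$ is large. Since $\sum_{d\in D_k}\lim_{j\to\mathfrak u}\mathbb E_j[1_{\{x_k=d\}}]\leq1$, the difference does not affect the double limit. By \eqref{biexact} we may also replace $\eta_k(x'_k)$ by $b_k\eta_k(x_k)$. As $f$ is invariant under the other factors of $D$, the sum over $s$ becomes $\sum_s\eta_k(x_k)(s)f(gs^{-1}\omega)$. Thus $\psi_k(f)=\psi_k(g^{-1}\cdot f)$.

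The trace preserving conditional expectation $\M_N\to\A$ is $(G\times H)$-equivariant, so it maps $\M_{K_k}$ into $\A\cap\M_{K_k}$. Composing it with a nonzero $\psi_k$ contradicts Lemma \ref{nondeg}(a).
\end{proof}

A fixed vector $f$ of $T$ satisfies $\int|f(\omega)-f(\omega')|^2\,d\lambda=0$. Taking a superlevel set of $|f|$, we find a Borel set $X\subset\{a>0\}$ such that $0<\sigma'(X)<\infty$ and $1_X(\omega)=1_X(\omega')$ for $\lambda$-almost every $(\omega,\omega')$. Let $\A_0\subset\A$ be the von Neumann algebra generated by the $(G\times D)$-translates of $1_X$.

\begin{claim}\label{atom}
The algebra $\A_0$ has a minimal projection under $1_X$.
\end{claim}

\begin{proof}[Proof of Claim \ref{atom}]
Let $W\subset X\times X$ be the set of pairs which are separated by no translate of $X$. Then $\lambda(W)=\sigma'(X)>0$, so $P_r(W)\neq0$. Every vector $\xi\in P_r(W)\mathcal L_r$ is $\A_0$-central and satisfies $1_X\xi=\xi$.

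Let $(z_S)_S$ be the join of all projections of finite trace in $\int^\oplus\M_{N_S}\,d\beta_r(S)$ which commute with $\A_0$. Spectral projections of $\xi\xi^*$ show that the field $(z_S1_X)_S$ is nonzero. Since $\A_0$ is invariant, we have $g\cdot z_S=z_S$ and $h\cdot z_S=z_{hS}$ for $g\in G$, $h\in H$ and almost every $S$.

Put $\widehat z(F)=\int w_F(S)z_S\,d\beta_r(S)$. Bessel's inequality gives $\sum_F\widehat z(F)^2\leq1$. Let $F_0\subset I_k$ be finite and nonempty, and let $K$ be its setwise stabilizer in $H$. Then $K/K_k$ is amenable. The operator
$$y=\sum_{F\,:\,F\cap I_k=F_0}\widehat z(F)^2$$
is $(G\times K)$-invariant and satisfies $\Psi_{H/K}(y)\leq1$. By Lemma \ref{nondeg}(b), $y=0$. Hence $\widehat z(F)=0$ for all $F\neq\emptyset$. So $z_S$ is almost everywhere equal to a $(G\times H)$-invariant projection $z$, which commutes with $\A_0$ and satisfies $z1_X\neq0$.

The field $(z_S)_S$ is a countable join of fields of finite trace. On the space $z\HH$ we therefore have $z(\A_0z,N_S)=1$ for almost every $S$. So there is a colouring of $I$ with $r$ colours such that this equality holds for the complements $S_1,\dots,S_r$ of all the colour classes. We have $(S_1\cap\cdots\cap S_j)\cup S_{j+1}=I$ for $j<r$, and $S_1\cap\cdots\cap S_r=\emptyset$. Applying Lemma \ref{meet}(a) repeatedly gives $z(\A_0z,\{1\})=1$.

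Thus $\A_0$ commutes with a finite rank projection which is not orthogonal to $1_X$. Consequently $\A_01_X$ has a normal character, and hence a minimal projection.
\end{proof}

Let $1_Y\leq1_X$ be a minimal projection of $\A_0$. It is a block, and $\sigma'(Y)<\infty$. Since $a$ is invariant, for small $\varepsilon>0$ the indicator $q$ of $Y\cap\{a>\varepsilon\}$ is a block with $\Tr_N(q)<\infty$.

Let $L<G\times H$ be the stabilizer of $q$. It contains $N$. By Lemma \ref{blocks}, the map $L/N\to G$ has finite kernel and finite index image, so $L/N$ has property (T). By Lemma \ref{nondeg}(c), the orbits of $L$ on $I$ are infinite. Theorem \ref{modules} shows that the $L$-space $q\HH$ is standard. Translating its decomposition, we see that $\bar q\HH$ is a standard $(G\times H)$-space, where $\bar q\in\A$ is the sum of the distinct translates of $q$.

The argument after Claim \ref{abelian} used only nondegeneracy and the stated properties of $\A$. It therefore applies to $\A z'$ acting on $z'\HH$, for any nonzero $(G\times H)$-invariant projection $z'\in\A$. A maximality argument finishes the proof.
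\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The algebra $\LL_\mu(G)$ is a II$_1$ factor, so $\theta$ preserves the normalized trace and is normal. Take $n=1$, $\pi(g)=\theta(u_g)$ and $z=z(\pi(G)'',N)$. The projection $z$ is $(G\times H)$-invariant, and $\pi(G)''z\prec^{\rm s}\LL_\nu(N)$. On $(1-z)\HH$ the representation $\pi$ is nondegenerate, so Theorem \ref{rigembed}(ii) applies.

If $z\neq0$, then $\LL_\mu(G)$ embeds into an amplification of $\LL_\nu(N)$. If $C$ has the Haagerup property, then so do $N$ and the amplifications of $\LL_\nu(N)$. These algebras then contain no II$_1$ factor with property (T) \cite{CJ85}, and so $z=0$.
\end{proof}

We now make the standard summand explicit.

\begin{thm}\label{explicit}
In the setting of Theorem \ref{main}, assume that $z=0$. Then the $(G\times H)$-space associated with $\theta$ is a countable direct sum $\bigoplus_j\mathrm{Ind}_{\Sigma_j}^{G\times H}(V_j)$, where $V_j$ is a finite dimensional $\Sigma_j$-space and
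$$\Sigma_j=\{(g,h)\in G_j\times\mathrm N_H(F_j)\mid\delta_j(g)=hF_j\}$$
for a finite index subgroup $G_j<G$, a finite subgroup $F_j<H$ and an injective homomorphism $\delta_j\colon G_j\to\mathrm N_H(F_j)/F_j$. We have
\begin{equation}\label{dimension}
t=\sum_j\frac{[G:G_j]\dim V_j}{|F_j|}.
\end{equation}
Moreover, $\chi$ is injective on $F_j$, and the centralizer of $\chi(F_j)$ in $D$ is nonamenable. The sum is finite if $D$ is a subgroup of a hyperbolic group.
\end{thm}

\begin{proof}
Choose one subspace $V_j$ from each orbit in a standard decomposition. Let $\Sigma_j$ be its stabilizer, $G_j$ the image of $\Sigma_j$ in $G$, and $F_j=\Sigma_j\cap H$. Lemma \ref{blocks} with $K=\{1\}$ shows that $F_j$ and $[G:G_j]$ are finite, and it gives \eqref{dimension}. Since there is a $G$-window, $\Sigma_j\cap G$ is also finite. It is normal in $G_j$ and $G$ is ICC, so it is trivial. This gives the description of $\Sigma_j$.

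The union of the supports of the elements of $F_j\cap N$ is a finite $\Sigma_j$-invariant subset of $I$. By Lemma \ref{nondeg}(c) it is empty, so $\chi$ is injective on $F_j$. A finite index subgroup of $\Sigma_j$ centralizes $F_j$, and its image in $D$ is nonamenable by the same lemma. Finally, the finite subgroups of a hyperbolic group have bounded order, so in that case \eqref{dimension} has finitely many terms.
\end{proof}

Conversely, let $\Sigma$ be a subgroup of the above form, and let $V$ be a finite dimensional $\Sigma$-space whose multiplier is the restriction of $\mu\times\bar\nu$. Then $\mathrm{Ind}_\Sigma^{G\times H}(V)$ is a normal $\LL_\mu(G)$-$\LL_\nu(H)$-bimodule which is finitely generated on the right. So it defines an embedding.

\section{Applications}

It remains to prove Corollary \ref{torsionfree} and Theorem \ref{super}.

\begin{proof}[Proof of Corollary \ref{torsionfree}]
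Let $\theta\colon\LL(G)\to\LL(H)^t$ be an embedding. The first assumption gives $z=0$ in Theorem \ref{main}. The second forces $F_j=\{1\}$ in Theorem \ref{explicit}. Hence $G_j$ embeds into $H$, and $t\in\mathbb N$ by \eqref{dimension}. Conversely, the graph of an embedding of a finite index subgroup of $G$ into $H$, together with $V=\mathbb C$, defines an embedding of $\LL(G)$ into an amplification of $\LL(H)$.

Suppose now that $p\in\LL(H)$. Then $t=\tau(p)\leq1$. So $p=1$, there is one summand, $G_1=G$, and $V_1=\mathbb Cu$ for a unit vector $u\in\ell^2H$. The vectors $uv_h$, $h\in H$, form an orthonormal basis, so $u$ is a unitary of $\LL(H)$. Invariance of $V_1$ under the graph of $\delta=\delta_1$ means that $\theta(u_g)uv_{\delta(g)}^*=\rho(g)u$ for a character $\rho$ of $G$.
\end{proof}

The next proof uses the comultiplication and height method of \cite{IPV10}, with the triple comultiplication of \cite{DV24} for twisted algebras.

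\begin{proof}[Proof of Theorem \ref{super}]
Put $M=\LL_\nu(H)$ and $Q=\LL_\mu(\Lambda)$. Let $\E$ be a nonzero bifinite $M$-$Q$-bimodule, viewed as an $(H\times\Lambda)$-space. Subbimodules of $\E$ are bifinite, so it suffices to find a block of finite rank. Write $\E=p(\mathbb C^m\otimes\ell^2\Lambda)$. Let $\sum_{s\in\Lambda}a_{g,s}\otimes v_s$ be the Fourier expansion of the operator by which $g\in H$ acts.

Consider $\mathcal F=\overline\E\otimes\E\otimes\overline\E$, with $H^3$ acting slot by slot and $\Lambda$ acting diagonally. The multiplier of $\Lambda$ is $\mu$, and there is a $\Lambda$-window. So $\mathcal F$ is a normal left $Q$-module. Put
$$\HH=\E\otimes_Q\mathcal F=p(\mathbb C^m\otimes\mathcal F).$$
This is a left $M$-module and a finitely generated right module over a twisted group algebra of $H^3$. We verify the hypotheses of Theorem \ref{rigembed}(ii) with $G=H$ and $n=3$.

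The group $H$ satisfies $(\ast)$ with $A=C^{(I)}$. The tensor product of a $\Lambda$-window in slot $k$ with $H$-windows in the other two slots is a $(\Lambda\times\widehat H_k)$-window on $\mathcal F$. So $\mathcal F$ is a normal module over the spatial tensor product of $Q$ and the twisted group algebra of $\widehat H_k$. It follows that the image of $M$ on $\HH$ is coarse.

Suppose that nondegeneracy fails. Then $\HH$ has a nonzero $(H\times K_k)$-invariant subspace $\HH_0$ which is finite over $K_k$. As $\E$ is bifinite, Frobenius reciprocity gives a nonzero bimodule map $\overline\E\otimes_M\HH_0\to\mathcal F$, whose domain is finite over $K_k$. So $\mathcal F$ has a nonzero $(\Lambda\times K_k)$-invariant projection on which $\Tr_{K_k}$ is finite. Apply $\Tr_H$ in the two slots other than $k$, and pass from $\overline\E$ to $\E$ if necessary. We obtain a nonzero $(C^{(I)}\times\Lambda)$-invariant operator $y\geq0$ on $\E$ with $\Tr_{C^{(I)}}(y)<\infty$. By Remark \ref{cut} we may assume that $\sum_{d\in H/C^{(I)}}d\cdot y$ is bounded. The infinitely many terms of this sum lie in $\M_\Lambda$ and have the same nonzero trace. This contradicts $\Tr_\Lambda(1)<\infty$.

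Theorem \ref{rigembed} now shows that $\HH$ is standard. By Lemma \ref{blocks} there is a nonzero finite dimensional subspace $V\subset\HH$ whose stabilizer $\Sigma<H\times H^3$ projects onto a finite index subgroup $H_0$ of the first factor.

Put $\mathrm{ht}(g)=\max_s\|a_{g,s}\|_{\rm HS}$. We claim that $\inf_{g\in H}\mathrm{ht}(g)>0$. Suppose instead that $\mathrm{ht}(g_j)\to0$. After passing to a subsequence, all $g_j$ lie in one coset $H_0g$. Choose $\gamma_j=(g_j,h_{j,1},h_{j,2},h_{j,3})\in\Sigma g$. Each $\gamma_j$ maps $g^{-1}V$ onto $V$, so the $\gamma_j$ do not tend weakly to $0$. On the other hand, the matrix coefficient of $\gamma_j$ between the vectors $\alpha\otimes\xi_1\otimes\xi_2\otimes\xi_3$ and $\alpha'\otimes\xi'_1\otimes\xi'_2\otimes\xi'_3$ of $\mathbb C^m\otimes\mathcal F$ is
$$\sum_{s\in\Lambda}\langle a_{g_j,s}\alpha,\alpha'\rangle\prod_{l=1}^3\langle s\,h_{j,l}\xi_l,\xi'_l\rangle.$$
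Take $\xi'_1$ and $\xi'_2$ in the dense subspaces of $\Lambda$-bounded vectors. Then the first two factors of the product have $\ell^2(\Lambda)$-norms bounded independently of $j$. By the Cauchy--Schwarz inequality the sum is $O(\mathrm{ht}(g_j))$. So $\gamma_j\to0$ weakly, a contradiction.

Let $e_s$ be the compression to $\E$ of the projection onto $\mathbb C^m\otimes\delta_s$. The operator $x_0=\sum_se_s\otimes e_s$ on $\E\otimes\E$ is a positive contraction in $\M_{\Delta\Lambda}$ of finite trace. For $g\in H$,
$$\Tr_{\Delta\Lambda}\big(x_0\,((g,g)\cdot x_0)\big)=\sum_s\Tr\big(e_s\,(g\cdot e_1)\big)^2=\sum_s\|a_{g,s}\|_{\rm HS}^4\geq\mathrm{ht}(g)^4.$$
Let $x$ be the element of minimal $2$-norm in the closed convex hull of the $\Delta H$-orbit of $x_0$. It is positive, has finite trace and is $\Delta(H\times\Lambda)$-invariant. By the last inequality it is nonzero. Since $H$ is ICC, Lemma \ref{recognition} applies with $L=H\times\Lambda$, $N=H$ and $K=\Lambda$. It gives a block of finite rank, which proves the first assertion.

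Finally, let $\Lambda$ be ICC and let $\E$ come from an isomorphism $M\to Q^t$. Then $\E$ is irreducible, so its standard decomposition is the orbit of a single subspace $V_0$. Apply Lemma \ref{blocks} on both sides. As both groups are ICC, the stabilizer of $V_0$ is the graph of an isomorphism $\delta\colon H_1\to\Lambda_1$ between finite index subgroups, and
$$t=[H:H_1]\dim V_0,\qquad t^{-1}=[\Lambda:\Lambda_1]\dim V_0.$$
Hence $t=1$, $H_1=H$, $\Lambda_1=\Lambda$ and $\dim V_0=1$. As in the proof of Corollary \ref{torsionfree}, a unit vector of $V_0$ is a unitary $u\in Q$ with $\theta(u_g)\in\mathbb T\,uv_{\delta(g)}u^*$ for all $g\in H$. If $\LL(H)\cong\LL(\Lambda)$, then $\Lambda$ is automatically ICC, and therefore $\Lambda\cong H$.
\end{proof}

\end{document}
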